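\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\ep}{{\varepsilon}}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{On the Expansion of Direct Products of Finite Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a direct product of non-abelian finite simple groups, and suppose that $K$ is generated by $d$ elements. When there is only one factor, $K$ is known to have an expanding Cayley graph of bounded degree. We prove that in general $K$ has a symmetric generating multiset of size at most $Cd$ with spectral gap at least $1/C$, where $C$ is an absolute constant. The size is optimal up to the value of $C$. The case of isomorphic factors settles a conjecture of Lubotzky and Shomroni. To handle the groups of rank one, we compare a smallest non-expanding set with its translates, adapting an argument of Moorman, Ralli and Tetali. We also show by example that a generating set can expand in every factor without expanding in the product.
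\end{abstract}

\section{Introduction}

A basic problem about a family of finite groups is whether generators can be chosen so that the Cayley graphs have bounded degree and a uniform spectral gap. For simple groups the answer is known.

\begin{theorem}[Kassabov, Lubotzky and Nikolov \cite{KLN,Kas,Lub}; Breuillard, Green and Tao \cite{BGT}]\label{thm_simple}
There is an absolute constant $C$ such that every non-abelian finite simple group has a symmetric generating set of size at most $C$ with spectral gap at least $1/C$.
\end{theorem}

The power $G^m$ of a simple group needs at least $\log m/\log|G|$ generators, so for powers the degree has to grow. Salehi Golsefidy and Li treated powers of $\SL_n(\F_p)$ with $n\ge3$ and $p\ge5$, and asked about $n=2$ (see \cite{LuS}, Theorem 1.3). In a recent paper on powers of groups of Lie type, Lubotzky and Shomroni proposed the following.

\begin{conjecture}[\cite{LuS}, Conjecture 1.4]\label{conj}
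There is an absolute constant $C$ such that, for every non-abelian finite simple group $G$, every $d$-generated power $G^m$ has a symmetric generating multiset of size at most $Cd$ with spectral gap at least $1/C$.
\end{conjecture}

We prove this conjecture, and we remove the assumption that the factors are isomorphic. Our main result (Theorem \ref{thm_main}) says that every $d$-generated direct product of finite quasisimple groups has a symmetric multiset $S$ with
$$|S|\le Cd\qquad\text{and}\qquad \gap(S)\ge 1/C.$$
In particular this covers the powers of $\SL_2(\F_p)$, $p\ge5$. It also gives expanders of bounded degree on $A_n^{\,n!}$, and on the product of all non-abelian simple groups up to any given order. For powers of groups of Lie type the theorem overlaps with the two works just mentioned, whose results we do not use.

Property (T) is a well-established source of expansion in products; see \cite{Kas2,EJ,EJK} for groups of Lie type and \cite{BK} for powers of alternating groups. It is not available for $\PSL_2(q)$ or for the Suzuki groups $\Sz(q)$. In bounded rank, Salehi Golsefidy and Srinivas \cite{GS} and Sabatini \cite{Sab} deduce expansion of a product from expansion of its factors, but with a bounded number of factors.

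\medskip

Our approach to rank one comes from the work of Moorman, Ralli and Tetali \cite{MRT} on the smallest eigenvalue of a Cayley graph. They compare an optimal almost-bipartition with its translates. The set on which two translates agree has small boundary, so expansion forces it to be either very large or very small. An argument of Freiman \cite{Freiman} turns this dichotomy into an exact homomorphism onto $\Z/2$, which is excluded by hypothesis.

We cannot assume expansion, since that is what we want to prove. Instead we make the comparison for a \emph{smallest} set with small boundary, whose minimality supplies the dichotomy. The translates with large overlap form an approximate subgroup that carries an almost invariant probability measure (Theorem \ref{thm_translates}). If this approximate subgroup were much smaller than the product, we would obtain an approximate homomorphism between factors. As in \cite{MRT} it can be made exact, and our choice of generators excludes it. The result is Theorem \ref{thm_rankone}, in which neither the number of factors nor their fields are bounded.

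\medskip

A second ingredient gives the linear dependence on $d$. Theorem \ref{thm_boolean} passes from $G^{2^{N-1}}$ to $G^{2^N}$ at the cost of a factor $1+O(2^{-N})$, so that the total loss is bounded. Together with a code made of permutations, it also handles the alternating groups. We use the classification of finite simple groups, and some of our generators are chosen at random. Examples \ref{ex_size} and \ref{ex_bad} show that the size of $S$ is optimal, and that expansion in each factor is not enough.

\subsection{Notations}

\emph{Simple} means finite, non-abelian and simple. A \emph{quasisimple} group is a perfect group whose quotient by its center is simple. We write $X\lesssim Y$ if $X\le CY$ for an absolute constant $C$. Sets and multisets are sampled uniformly.

Let $S$ be a symmetric multiset in a finite group $K$. Its Cayley graph has edges $x\sim sx$, and $\gap(S)=1-\lambda_2$, where $\lambda_2$ is the second eigenvalue of the normalized adjacency operator $T_S$. A positive gap implies that $S$ generates $K$. A family of groups is \emph{good} if each member has an $S$ with $|S|\lesssim1$ and $\gap(S)\gtrsim1$. For a probability measure $\eta$ on $K$, put
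$$\Phi(\eta)=\tfrac12\,\Ex_{s\in S}\|s\eta-\eta\|_1 .$$
This is convex in $\eta$ and does not increase on passing to a quotient of $K$. For a non-empty set $B$ we write $\Phi(B)$ for its value on the uniform measure on $B$. This is the probability that $sb\notin B$, for $s\in S$ and $b\in B$.

Given a vector $v$ in a unitary representation, put $\E(g)=\|gv-v\|^2$. For a multiset, a subgroup or a measure, $\E$ denotes the average. Inequalities for $\E$ are asserted for all representations and all $v$, so they transfer along homomorphisms. We use four elementary facts.
\begin{enumerate}
\item[(E1)] $\E(g^{-1})=\E(g)$ and $\E(g_1\cdots g_r)\le r\sum_i\E(g_i)$.
\item[(E2)] For a subgroup $H$ we have $\E(H)=2\|v-P_Hv\|^2$, where $P_H$ projects onto the $H$-invariant vectors. Hence $\E(h)\le2\E(H)$ for $h\in H$.
\item[(E3)] $\gap(S)\ge\gamma$ if and only if $\E(S)\ge\gamma\E(K)$, and it suffices to check irreducible representations. If $K=\prod K_i$, it therefore suffices that $\E(S)\ge\gamma\E(K_i)$ for every $i$.
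\item[(E4)] Let $\nu$ be a probability measure on an elementary abelian $2$-group $W$. If every non-trivial character equals $-1$ with $\nu$-probability at least $\delta$, then $\E(\nu)\ge2\delta\E(W)$.
\end{enumerate}
Thus quotients of good groups are good, and so are products of boundedly many good groups. Our use of (E4) is in the spirit of Alon, Lubotzky and Wigderson \cite{ALW}.

We also use the following theorem of Liebeck and Shalev \cite{LiS}. If $N$ is a non-trivial normal subset of a simple group $G$, then $N^r=G$ for all $r\ge C\log|G|/\log|N|$, with $C$ absolute. Moreover, every element of $G$ is a product of boundedly many involutions.

\section{Results}

We begin with tools that do not depend on the type of the factors. We then treat the groups of rank one, and finally combine all the families.

\subsection{General results}

The first theorem is our form of the comparison with translates. The count at the end of its proof follows Tao (\cite{Tao}, Proposition 4.5).

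\begin{theorem}\label{thm_translates}
For all $M\ge100$ and $\ep>0$ there is $\phi_0>0$ with the following property. Let $S$ be a symmetric multiset in a finite group $K$, and let $B_0\subset K$ satisfy $\Phi(B_0)\le\phi_0$. Then there are a symmetric set $A\ni1$ and a probability measure $\eta$ supported on $A$ such that
$$\Phi(\eta)\le 24/M\qquad\text{and}\qquad |A^r|\le(M|K|^{2\ep})^{5r}|B_0|\quad\text{for all }r\ge1.$$
\end{theorem}

\begin{proof}
For a non-empty set $B$ write $B_g=B\cap Bg$. If $b,b'\in B$ are independent, then $b^{-1}b'$ equals $g$ with probability $|B_g|/|B|^2$. Right translations are automorphisms of the Cayley graph. An edge leaving $B_g$ either leaves $B$ from a point of $Bg$, or leaves $Bg$ from a point of $B$. Summing over $g$ gives
\begin{equation}\label{eq_overlap}
\Ex\,\Phi(B_{b^{-1}b'})\le2\Phi(B).
\end{equation}

Put $k=\lceil1/\ep\rceil$, $\phi_j=M^{j-k}$ and $T=|K|^\ep$. Let $V_j$ be the least size of a non-empty set with $\Phi\le\phi_j$. Since $|K|\ge V_0\ge\dots\ge V_k\ge1$, some $j<k$ has $V_{j+1}\ge V_j/T$. Let $B$ attain $V_j$, so that $|B|\le|B_0|$ and $\Phi(B)\le1/M$. By \eqref{eq_overlap}, with probability at least $1-2/M$ the set $B_{b^{-1}b'}$ has $\Phi\le\phi_{j+1}$. In that event $b^{-1}b'$ belongs to
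$$P=\{g:|B_g|\ge|B|/T\},$$
a set of size at most $T|B|$.

Let $D$ consist of those $b\in B$ for which $b^{-1}b'\in P$ for at least $3/4$ of all $b'\in B$. Then $|B\setminus D|\le8|B|/M$, so $\Phi(D)\le9/(M-8)\le10/M$. For $b_1,b_2\in D$, the identity $b_1^{-1}b_2=(b_1^{-1}b')(b_2^{-1}b')^{-1}$ gives at least $|B|/2$ representations of $b_1^{-1}b_2$ in $PP^{-1}$. Hence
$$|D^{-1}D|\le2T^2|B|\le R|D|,\qquad\text{where }R=MT^2.$$

Define $A=\{x:|D\cap xD|\ge|D|/R^3\}$. Choose $g$ with probability $|D_g|/|D|^2$, then choose $c,c'\in D_g$ independently, and let $\eta_0$ be the law of $c'c^{-1}$. Given $g$ and $c$, this element is uniform on $D_gc^{-1}$. By convexity and \eqref{eq_overlap}, $\Phi(\eta_0)\le20/M$.

The probability that $|D_g|<|D|/R^2$ is at most $|D^{-1}D|/(R^2|D|)\le1/R$. The remaining values of $g$ contribute to $\eta_0(x)$ at most
$$\frac{R^2}{|D|^3}\,\#\{(c,g):c,xc\in D_g\}=\frac{R^2}{|D|^3}\,|D\cap xD|^2 .$$
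Since $\sum_x|D\cap xD|=|D|^2$, the sum of these terms over $x\notin A$ is at most $1/R$. So $\eta_0(A)\ge1-2/M$. Conditioning $\eta_0$ on $A$ gives a measure $\eta$ with $\Phi(\eta)\le24/M$.

Finally, fix $b_0\in D$, and for each $z\in A^r$ fix a factorization $z=x_1\cdots x_r$ in $A$. Each $x_i$ can be written as $c_ic_i'^{-1}$, with $c_i,c_i'\in D$, in at least $|D|/R^3$ ways. The tuple
$$(b_0^{-1}c_1,\ c_1'^{-1}c_2,\ \dots,\ c_r'^{-1}b_0)\in(D^{-1}D)^{r+1}$$
has product $b_0^{-1}zb_0$. It therefore determines $z$, and then all the $c_i$ and $c_i'$. Thus $|A^r|(|D|/R^3)^r\le(R|D|)^{r+1}$, and $|A^r|\le R^{5r}|B_0|$.
\end{proof}

The set $B_0$ will come from the following lemma, which is essentially due to Arora, Barak and Steurer \cite{ABS}.

\begin{lemma}\label{lem_abs}
Let $|K|\ge2$, $0<\alpha\le1$ and $0<\lambda\le\alpha/8$. If $T_S$ has at least $|K|^\alpha$ eigenvalues in $[1-\lambda,1]$, then some $B_0\subset K$ has $|B_0|\le4|K|^{1-\alpha/2}$ and $\Phi(B_0)\le6\sqrt{\lambda/\alpha}$.
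\end{lemma}

\begin{proof}
Put $T=(I+T_S)/2$, $n=\lfloor\alpha\log|K|/(4\lambda)\rfloor\ge1$ and $f=T^n\delta_1$. Then
$$\|f\|_2^2=\operatorname{tr}(T^{2n})/|K|\ge|K|^{\alpha-1}e^{-2n\lambda}\ge|K|^{\alpha/2-1}.$$
As $T$ is positive semidefinite, $j\mapsto\langle T^j\delta_1,\delta_1\rangle$ is log-convex. Hence $\langle Tf,f\rangle/\|f\|_2^2\ge|K|^{-1/(2n)}\ge1-4\lambda/\alpha$. Let $f'=(f-\|f\|_2^2/4)_+$. Since $\|f\|_1=1$, the support of $f'$ has size at most $4/\|f\|_2^2$, and $\|f'\|_2^2\ge\|f\|_2^2/2$. Truncation does not increase the Dirichlet form, so $\langle(I-T_S)f',f'\rangle\le(16\lambda/\alpha)\|f'\|_2^2$. The Cheeger argument now gives a level set of $f'$ with $\Phi^2\le32\lambda/\alpha$.
\end{proof}

Centers are removed by a standard argument, familiar from Serre's theorem on central extensions and property (T).

\begin{lemma}\label{lem_center}
Let $\tilde K$ be a finite perfect central extension of $K$. Form $\tilde S$ from one lift of each element of $S$, together with the inverses of these lifts. Then $\gap(\tilde S)\ge\gap(S)/4$.
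\end{lemma}

\begin{proof}
Let $v$ be a unit vector in a non-trivial irreducible representation $V$ of $\tilde K$. Then $\dim V\ge2$, and $V\otimes\bar V$ is a representation of $K$. For the vector $v\otimes\bar v$ we have $\E(K)=2(1-1/\dim V)\ge1$, while $\E(S)$ is at most twice the value of $\E(\tilde S)$ for $v$. Apply (E3).
\end{proof}

Next we show that linear functions control a power of a simple group. For $g\in G$ and $\ell:\Omega\to\F_2$, let $g^\ell\in G^\Omega$ be equal to $g$ where $\ell=1$ and to the identity elsewhere. The proof estimates angles between spaces of invariant vectors, a method used in \cite{DJ,EJ}.

\begin{theorem}\label{thm_boolean}
Let $G$ be simple, let $\Omega=\F_2^N$ with $N\ge1$, and let $\Delta\le G^\Omega$ be the diagonal subgroup. Then
$$\E(G^\Omega)\lesssim\E(\Delta)+\max_{\iota,\ell}\E(\iota^\ell),$$
where $\iota$ runs over the involutions of $G$ and $\ell$ over the linear functionals on $\Omega$.
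\end{theorem}

\begin{proof}
For $\ell\ne0$, let $K_\ell\le G^\Omega$ consist of the functions that depend only on $\ell(x)$. Each of them is a product of one element of $\Delta$ and boundedly many elements $\iota^\ell$. So it suffices to prove
\begin{equation}\label{eq_boolean}
\E(G^\Omega)\le C_N\,\Ex_{\ell\ne0}\,\E(K_\ell),\qquad C_N=\prod_{j=2}^N\Bigl(1-\frac2{2^j-1}\Bigr)^{-1},
\end{equation}
because the numbers $C_N$ are bounded. For $N=1$ this is an equality.

Let $N\ge2$. For $h\in\Omega\setminus\{0\}$, let $K^h\cong G^{\Omega/\langle h\rangle}$ be the group of $h$-periodic functions, and put $Q_h=P_{K^h}$. Consider a non-trivial irreducible representation $\bigotimes_{x\in\Omega}V_x$. Let $\Sigma$ be the set of $x$ for which $V_x$ is non-trivial, and put $k=|\Sigma|$. If $x\in\Sigma$ and $x+h\notin\Sigma$, then $Q_h=0$. So $Q_h\neq0$ requires $\Sigma+h=\Sigma$, and there are at most $k-1$ such $h$.

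We claim that $\|Q_hQ_{h'}\|\le3^{-k/4}$ for $h\ne h'$. Both projections are tensor products over the cosets of $\langle h,h'\rangle$, and at least $k/4$ cosets meet $\Sigma$. Take a coset containing a point $x\in\Sigma$, and put $V=V_x$. On this coset, the range of $Q_h$ is invariant under the diagonal action of $G$ on $V_{x+h}\otimes V$. The range of $Q_{h'}$ is invariant under the diagonal action on $V\otimes V_{x+h'}$. Both ranges are non-zero only if $V_{x+h}\cong V_{x+h'}\cong V^*$. The two spaces of invariants in $V^*\otimes V\otimes V^*$ then consist of the vectors
$$(\dim V)^{-1/2}\sum_ie_i^*\otimes e_i\otimes b\qquad\text{and}\qquad(\dim V)^{-1/2}\sum_ia\otimes e_i\otimes e_i^*,$$
where $(e_i)$ is an orthonormal basis of $V$. Their inner product has modulus at most $\|a\|\|b\|/\dim V$. A simple group has no non-trivial representation of degree less than $3$, and the claim follows.

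The norm of $\sum_hQ_h$ equals that of the block matrix $(Q_hQ_{h'})_{h,h'}$. Bounding the latter by row sums gives
$$\Bigl\|\sum_hQ_h\Bigr\|\le1+(k-2)_+3^{-k/4}\le2.$$
By (E2), $\Ex_h\E(K^h)\ge(1-2/(2^N-1))\E(G^\Omega)$. Apply \eqref{eq_boolean} inductively to each $K^h$. A random non-zero functional that vanishes on a random $h$ is uniform among the non-zero functionals, so the induction closes.
\end{proof}

The functionals will be supplied by a random linear code.

\begin{lemma}\label{lem_code}
Let $a\ge2$ and $D\ge5N/a$. Choose linear maps $\phi_1,\dots,\phi_D:\F_2^N\to\F_2^a$ independently and uniformly. With probability at least $1-2^{-N/4}$, every $x\neq0$ has $\phi_j(x)\ne0$ for at least $D/4$ indices $j$.
\end{lemma}

\begin{proof}
The probability of failure is at most $2^N2^D2^{-3aD/4}\le2^{N-aD/4}\le2^{-N/4}$.
\end{proof}

Call a subgroup $H$ of a simple group $G$ \emph{$c$-large} if at least $|G|^c$ elements of $G$ are conjugate into $H$. Such subgroups are enough to control a product.

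\begin{lemma}\label{lem_transfer}
Fix an absolute constant $c>0$. Consider products $K=\prod_iG_i$ of simple groups, with $c$-large subgroups $H_i\le G_i$ and a symmetric multiset $T$ in $K$ such that $|T|\lesssim1$ and $\E(\prod_iH_i)\lesssim\E(T)$. These products are good. In particular, $\prod_iG_i$ is good whenever $\prod_iH_i$ is.
\end{lemma}

\begin{proof}
Take generators $s_{i,a}$ of $G_i$ from Theorem \ref{thm_simple}, with $a$ in a bounded range. By the theorem of Liebeck and Shalev,
$$s_{i,a}=\prod_{b=1}^ru_{i,a,b}\,h_{i,a,b}\,u_{i,a,b}^{-1},\qquad h_{i,a,b}\in H_i,\quad r\lesssim1.$$
Form $S$ by adding to $T$ the elements $u_{a,b}=(u_{i,a,b})_i$ and their inverses. Since $h_{i,a,b}$ is supported on the $i$th factor, the same identity holds in $K$ with $u_{a,b}$ in place of $u_{i,a,b}$. By (E1) and (E2), $\E(s_{i,a})\lesssim\E(S)$. Hence $\E(G_i)\lesssim\E(S)$ for every $i$, and (E3) applies.
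\end{proof}

\subsection{Results for groups of rank one}

Let $G$ be $\PSL_2(q)$ or $\Sz(q)$, with $q$ large. Then $q\le|G|\le q^5$. Non-trivial irreducible characters have degree at least $(q-1)/2$ and $(q-1)\sqrt{q/2}$ respectively. Centralizers of non-identity elements have order at most $q+1$ and $q^2$ respectively (see \cite{Suz} for the Suzuki groups). Since $|\chi(g)|^2\le|C_G(g)|$, we obtain, for irreducible $\chi\ne1$ and $g\ne1$,
\begin{equation}\label{eq_char}
\chi(1)\ge|G|^{1/6},\qquad|\chi(g)|\le q^{-1/3}\chi(1).
\end{equation}
By the Frobenius formula, the $16$th power of every non-trivial conjugacy class is all of $G$.

The use of girth and of eigenvalue multiplicities in the next proof goes back to Bourgain and Gamburd \cite{BG}, and Step 1 follows the idea of \cite{GHSSV}. The trees in Step 3 and the approximate homomorphisms in Step 4 are modeled on Varj\'u's work \cite{Varju}. Theorem \ref{thm_translates} replaces the non-concentration estimates on subgroups that are needed in \cite{BG,Varju}.

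\begin{theorem}\label{thm_rankone}
There is an absolute constant $\beta>0$ such that the finite products $\prod_iG_i$, with $G_i\in\{\PSL_2(q_i),\Sz(q_i)\}$ and $\sum_iq_i^{-1/20}\le\beta$, are good.
\end{theorem}

\begin{proof}
We take $\beta\le1/20$ small, which makes every $q_i$ as large as we need. For a set $J$ of indices, write $G_J=\prod_{i\in J}G_i$, let $\pi_J$ be the projection onto $G_J$, and put $w(J)=\log|G_J|$.

\medskip\noindent\emph{Step 1: the generators.}
We first find $a,b\in\prod_iG_i$ with the following property. For every non-empty $J$ and every non-empty $E\subset G_J$,
\begin{equation}\label{eq_small}
|E|\le e^{w(J)/130}\quad\Longrightarrow\quad\Phi(E)\ge1/80\ \text{ with respect to }\{a^{\pm1},b^{\pm1}\}.
\end{equation}

The group $\SL_2(q)$ contains the matrices $t(x)=\diag(x,x^{-1})$, $x\in\F_q^*$. The group $\Sz(q)\le\SL_4(q)$ contains $t(x)=\diag(x^{\theta+1},x^\theta,x^{-\theta},x^{-\theta-1})$, where $\theta=\sqrt{q/2}$ \cite{Suz}. Let $\alpha\le\sqrt q$ be the largest exponent in $t(x)$. Each of the two groups has the form $B\cup B\omega B$, where $B$ is its lower triangular subgroup, of index greater than $q$, and $\omega$ is antidiagonal. The top right entry vanishes only on $B$, and multiplication by $\omega$ permutes the corners. So we can fix $g$ such that all four corner entries of both $g$ and $g^{-1}$ are non-zero.

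Take a non-trivial reduced word of length $l\le n$, and evaluate it at $t(x)$ and $gt(x)g^{-1}$, with $x$ an indeterminate. The coefficient of $x^{\alpha l}$ is a non-zero matrix multiplied by corner entries of $g^{\pm1}$. So some entry is a non-constant Laurent polynomial with exponents in $[-\alpha n,\alpha n]$. The word therefore takes a value $\pm I$ for at most $4\alpha n$ elements $x\in\F_q^*$, a proportion of at most $5n/\sqrt q$.

In the $i$th factor put $a_i=t(x_i)$ and $b_i=gt(x_i)g^{-1}$, with the $x_i\in\F_{q_i}^*$ uniform and independent. Fix $J$, and put $L=\sum_{i\in J}\log q_i\ge w(J)/5$ and $n=2\lceil L\rceil\le3L$. If $q_i\ge L^{10}$, then $5n/\sqrt{q_i}\le q_i^{-1/3}$. There are at most $\beta\sqrt L$ other indices, and they contribute at most $10\beta\sqrt L\log L\le L/2$ to $L$. Thus a fixed non-trivial word of length at most $n$ vanishes in $G_J$ with probability at most $e^{-L/6}$.

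Let $Y_J$ be the probability, given the $x_i$, that the $n$-step random walk on the free group ends at a non-trivial word that vanishes in $G_J$. By Markov's inequality, $Y_J>e^{-L/12}$ has probability at most $e^{-L/12}$. Summed over all non-empty $J$, this is at most $\prod_i(1+q_i^{-1/12})-1\le e^\beta-1<1$. So we may fix the $x_i$ such that $Y_J\le e^{-L/12}$ for every $J$.

By Kesten's bound for the free group, the $n$-step return probability in $G_J$ is at most $(3/4)^L+e^{-L/12}\le e^{-L/13}$. As $n$ is even, this bounds every $n$-step transition probability. If $|E|\le e^{L/26}$, Jensen's inequality for the spectral measure of $1_E$ gives
$$(1-\Phi(E))^n\le|E|e^{-L/13}\le e^{-L/26}.$$
This proves \eqref{eq_small}.

Now identify isomorphic factors with one another. Take elements $s_1,\dots,s_k$, $k\lesssim1$, whose coordinates are the generators of Theorem \ref{thm_simple}, using the same generators in identical factors. Take also an element $z$ whose coordinates in identical factors are distinct. This is possible because $G_i$ occurs at most $q_i^{1/20}$ times. Let $S$ consist of $a,b,z,s_1,\dots,s_k$ and their inverses.

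\medskip\noindent\emph{Step 2: an approximate subgroup.}
Suppose that $T_S$ has an eigenvalue at least $1-\lambda$ in a non-trivial irreducible representation, where $\lambda>0$ is a small constant. Let $\Sigma$ be the set of factors that act non-trivially, and work in $K=G_\Sigma$. By \eqref{eq_char}, the eigenvalue has multiplicity at least $|K|^{1/6}$ in $\ell^2(K)$. Apply Lemma \ref{lem_abs} and Theorem \ref{thm_translates}. Given $M$ and $\ep$, if $\lambda$ is small enough we obtain $A$ and $\eta$ with $\Phi(\eta)\le24/M$ and
\begin{equation}\label{eq_upper}
|A^r|\le4(M|K|^{2\ep})^{5r}|K|^{11/12}\qquad(r\ge1).
\end{equation}
We fix $M$ to be an absolute constant so large that the following hold.
\begin{enumerate}
\item[(a)] $S\subset A^2$. Indeed, the supports of $s\eta$ and $\eta$ must meet.
\item[(b)] Every marginal $\eta_i$ is within $10^{-6}$ of uniform in $\ell^1$. To see this, apply the spectral gap of $G_i$ to $\sqrt{\eta_i}$, using $\|s\sqrt{\eta_i}-\sqrt{\eta_i}\|_2^2\le\|s\eta_i-\eta_i\|_1$.
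\item[(c)] $|\pi_J(A)|\ge e^{w(J)/130}$ for every $J\subset\Sigma$. Otherwise \eqref{eq_small} applies to all level sets of the projection of $\eta$ to $G_J$, and integrating over the levels gives $\Phi(\eta)\ge1/(20|S|)$.
\end{enumerate}
The constants in Steps 3 and 4 do not depend on $\ep$.

\medskip\noindent\emph{Step 3: filling a block of factors.}
We claim that every non-empty $J\subset\Sigma$ has a subset $J'$ with
\begin{equation}\label{eq_block}
w(J')\ge w(J)/1000\qquad\text{and}\qquad\pi_{J'}(A^{r_0})=G_{J'},
\end{equation}
where $r_0$ is an absolute constant.

Order $J$, and regard a set $E\subset G_J$ as a tree. A \emph{fiber at $i$} is the set of $i$th coordinates that extend a given prefix. Fix $\kappa\in(0,1)$, and call a fiber at $i$ \emph{large} if it has at least $|G_i|^\kappa$ elements. Working backwards from the last coordinate, keep at each $i$ either the prefixes with large fibers or the other prefixes, whichever retains at least half of the remaining points. This does not alter the surviving fibers at later coordinates. We obtain $E'\subset E$ and $I\subset J$ such that all fibers of $E'$ at indices in $I$ are large, and
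\begin{equation}\label{eq_prune}
\log|E|\le|J|\log2+w(I)+\kappa\,w(J\setminus I).
\end{equation}

First take $E=\pi_J(A)$ and $\kappa=1/400$. By (c), the resulting set $I_1$ has $w(I_1)\ge w(J)/400$. Sample $X\in E'$ by choosing each coordinate uniformly from its fiber. Put $p=3500$, and let
$$Z=X^{(1)}g_1X^{(2)}\cdots g_{p-1}X^{(p)}\in\pi_J(A^{2p}),$$
where the $X^{(j)}$ are copies of $X$, the $g_j$ are drawn from the projection of $\eta$, and all are independent.

Fix $i\in I_1$, and condition on the earlier coordinates of all the $X^{(j)}$. The $X^{(j)}_i$ are then independent, and their laws $F_j$ are uniform on sets of size at least $q_i^{1/400}$. For a non-trivial irreducible representation $\rho$ of $G_i$, with degree $d_\rho$ and character $\chi$, \eqref{eq_char} gives
$$\|\widehat F_j(\rho)\|_{HS}^2/d_\rho=\Ex_{x,x'\sim F_j}\,\chi(x^{-1}x')/d_\rho\le q_i^{-1/400}+q_i^{-1/3}\le q_i^{-1/500}.$$
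Let $F$ be the law of $Z_i$ when the $g_j$ are also given, and let $u$ be the uniform measure on $G_i$. If the $i$th coordinates of the $g_j$ were uniform, Plancherel's formula and Schur orthogonality would give
$$\Ex\|F-u\|_1^2\le\sum_{\rho\ne1}d_\rho^2\prod_{j=1}^p\frac{\|\widehat F_j(\rho)\|_{HS}^2}{d_\rho}\le q_i^{5-p/500}=q_i^{-2}.$$
By (b), we actually have $\Ex\|F-u\|_1\le q_i^{-1}+10^{-6}p\le1/100$. By Fano's inequality, the entropy of $F$ is at least $(1-\frac12\|F-u\|_1)\log|G_i|-\log2$. Its mean is therefore at least $0.99\log|G_i|$.

The earlier coordinates of $Z$ are functions of the variables on which we conditioned. So the chain rule shows that $\pi_{I_1}(Z)$ has entropy at least $0.99\,w(I_1)$, and hence $\log|\pi_{I_1}(A^{2p})|\ge0.99\,w(I_1)$.

Now prune $\pi_{I_1}(A^{2p})$ with $\kappa=0.95$. By \eqref{eq_prune}, we obtain $J'\subset I_1$ with $w(J')\ge0.6\,w(I_1)$. Gowers (\cite{Gowers}, Theorem 3.3) showed that three subsets of a finite group $G$ have product $G$ if the product of their sizes exceeds $|G|^3/D$, where $D$ is the least degree of a non-trivial representation. By \eqref{eq_char} this applies to any three fibers at an index of $J'$. We can therefore choose three points of the pruned tree, one coordinate at a time, whose product has any prescribed projection to $G_{J'}$. This proves \eqref{eq_block} with $r_0=6p$.

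\medskip\noindent\emph{Step 4: joining blocks.}
Suppose that $\pi_I(A^r)=G_I$ and that $J=\Sigma\setminus I$ is non-empty. We start with $I=\emptyset$ and $r=1$. Choose a section $\sigma:G_I\to A^r$ of $\pi_I$. For independent uniform $x,x'\in G_I$, consider
$$y_0=\sigma(x)\sigma(x')\sigma(xx')^{-1}\qquad\text{and}\qquad y_s=s\,\sigma(x)\,\sigma(\pi_I(s)x)^{-1}\quad(s\in S).$$
All of these lie in $A^{4r}$ and are trivial on $I$. We claim that, for each $j\in J$, one of them is non-trivial at $j$ with probability greater than $1/20$.

Suppose not. Then the coordinate map $\sigma_j:G_I\to G_j$ is multiplicative on at least $95\%$ of all pairs. Such a map agrees with a homomorphism $f$ on at least $90\%$ of all points \cite{BCLR}. For each $s\in S$, some $x$ then satisfies the three conditions $(y_s)_j=1$, $\sigma_j(x)=f(x)$ and $\sigma_j(\pi_I(s)x)=f(\pi_I(s)x)$. It follows that $f(\pi_I(s))$ is the $j$th coordinate of $s$. In particular $f$ is onto, so it is the projection to some factor $G_i$, $i\in I$, followed by an isomorphism $G_i\to G_j$. This isomorphism preserves the coordinates of $s_1,\dots,s_k$, so it is the identity. Then $z_i=z_j$, a contradiction.

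By averaging, some $y\in A^{4r}$ is trivial on $I$ and has support $J_0\subset J$ with $w(J_0)\ge w(J)/(20(|S|+1))$. Apply \eqref{eq_block} to $J_0$, obtaining $J'\subset J_0$. Products of $16$ conjugates of $y$ by elements of $A^{r_0}$ are trivial on $I$ and take every value on $J'$. Hence
$$\pi_{I\cup J'}\bigl(A^{r+16(4r+2r_0)}\bigr)=G_{I\cup J'},\qquad w(J')\gtrsim w(\Sigma\setminus I).$$

After boundedly many repetitions, $w(\Sigma\setminus I)\le w(\Sigma)/24$. So $|A^r|\ge|K|^{23/24}$ for an absolute constant $r$. Take $\ep=1/(480r)$, which fixes $\lambda$. Then \eqref{eq_upper} gives $|K|^{1/48}\le4M^{5r}$, which is false if $\beta$ is small. We conclude that $\gap(S)\ge\lambda$.
\end{proof}

\subsection{Results for all simple groups}

We need three families of good products. The first is obtained by Kassabov's method \cite{Kas2}.

\begin{lemma}\label{lem_basic}
The following finite products are good.
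\begin{enumerate}
\item[(P1)] Products of groups $\SL_{3k}(q)$ in which each $\SL_{3k}(q)$ occurs at most $q^{k^2}$ times.
\item[(P2)] Products of groups $\SL_2(p)$ over distinct primes $p$.
\item[(P3)] Products of groups $\SL_2(q_i)$ or $\Sz(q_i)$ with $\sum_iq_i^{-1/20}\le\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R=\Z\langle x_1,x_2,x_3\rangle$ be the free associative ring. The elementary group $\EL_3(R)$ has property (T), by Ershov and Jaikin-Zapirain \cite{EJ}, so its finite quotients are good. The ring $M_k(\F_q)$ is generated by the cyclic permutation matrix and $\zeta e_{11}$, where $\zeta$ generates $\F_q^*$. Send $x_1,x_2$ to these two matrices and $x_3$ to an arbitrary matrix $X$. Distinct triples $(k,q,X)$ give distinct maximal ideals of $R$, since an automorphism fixing the two generators is trivial. By the Chinese remainder theorem, $R$ maps onto any finite product of these matrix rings. As $\EL_3(M_k(\F_q))=\SL_{3k}(q)$, this proves (P1).

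Family (P2) consists of congruence quotients of $\SL_2(\Z)$, which are good by Selberg's theorem \cite{Selberg}. Family (P3) is good by Theorem \ref{thm_rankone} and Lemma \ref{lem_center}.
\end{proof}

By the classification, every sufficiently large simple group $G$ falls into one of three cases. In each case the subgroup described is $c$-large for an absolute $c>0$.
\begin{enumerate}
\item[(i)] $G=A_n$. It contains $\SL_{3k}(2)$, acting on $\F_2^{3k}$, where $8^k\le n<8^{k+1}$. A transvection moves at least $n/16$ points. An involution moving a fixed positive proportion of the points has $\exp(\Omega(n\log n))$ conjugates.
\item[(ii)] $G$ is classical over $\F_q$, of untwisted rank $n\ge9$. A Levi subgroup contains a non-trivial image of $\SL_{3k}(q)$, where $k=\lfloor n/6\rfloor$, and $|G|\le q^{O(k^2)}$.
\item[(iii)] $G$ is of Lie type over $\F_q$, of untwisted rank at most $8$. It is $\Sz(q)$, or it contains $\SL_2(q)$ or $\PSL_2(q)$, and $|G|\le q^{O(1)}$.
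\end{enumerate}

\begin{theorem}\label{thm_distinct}
Finite products of pairwise non-isomorphic simple groups are good.
\end{theorem}

\begin{proof}
We may discard the factors of bounded order and divide the rest into boundedly many families. To each family we apply Lemmas \ref{lem_basic} and \ref{lem_transfer}.

In case (i), $\SL_{3k}(2)$ is used at most $8^{k+1}\le2^{k^2}$ times once $k\ge4$, so (P1) applies. In case (ii), each pair $(k,q)$ is used boundedly often, so (P1) applies after subdividing. In case (iii), write $q=p^f$. If $f\le20$, the image of $\SL_2(p)$ is still $c$-large for an absolute $c$. Each $p$ is used boundedly often, so (P2) applies after subdividing. The remaining groups have $f>20$ and include all large Suzuki groups. The series $\sum_p\sum_{f>20}p^{-f/20}$ converges, so (P3) applies once the small groups have been discarded.
\end{proof}

\begin{theorem}\label{thm_seed}
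There is an absolute $c>0$ such that one can choose, for every simple group $G$, an integer $m_0\ge\max(4,|G|^c)$ for which the groups $G^{m_0}$ are good.
\end{theorem}

\begin{proof}
For groups of bounded order take $m_0=4$. In case (ii) take $m_0=q^{k^2}$, and in case (iii) take $m_0=\lfloor\beta q^{1/20}\rfloor$. Lemmas \ref{lem_basic} and \ref{lem_transfer} apply.

It remains to treat $G=A_n$ with $n$ large. Fix $b=\lfloor n/5\rfloor$ disjoint blocks of five points, each identified with $\{1,\dots,5\}$. Put
$$r=\lfloor b/4\rfloor,\qquad a=\lfloor\tfrac12\log_2n\rfloor,\qquad N=\lfloor ar/5\rfloor.$$
Label the blocks by elements of $\F_2^a$, using each label at least $2r/2^a$ times. Choose random linear maps $\phi_1,\dots,\phi_r:\F_2^N\to\F_2^a$. Let $\Omega$ be the set of $x\in\F_2^N$ for which no value occurs more than $2r/2^a$ times among $\phi_1(x),\dots,\phi_r(x)$. By Chernoff's bound, each $x\ne0$ lies in $\Omega$ with probability $1-o(1)$. We can thus fix the maps so that the conclusion of Lemma \ref{lem_code} holds and $|\Omega|\ge2^{N-1}\ge|G|^c$.

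For $x\in\Omega$, choose $t_x\in A_n$ that permutes the blocks, respects their identifications, and sends block $j$ to a block labeled $\phi_j(x)$ for every $j\le r$. The parity can be corrected by first swapping two blocks of index greater than $r$. Put $t=(t_x)\in G^\Omega$. Let $T$ consist of $t^{\pm1}$ and a generating set from Theorem \ref{thm_simple} for the diagonal subgroup $\Delta\le G^\Omega$. Every word of bounded length in $t^{\pm1}$ and elements of $\Delta$ has $\E\lesssim\E(T)$.

Fix an involution $\iota\in A_5$, and write it as a commutator $[h,h']$ in $A_5$. Let $\xi$ be a linear functional on $\F_2^a$, and let $M\subset\{1,\dots,r\}$. Let $h_\xi\in\Delta$ act as $h$ on the blocks whose label has $\xi=1$, and let $h'_M\in\Delta$ act as $h'$ on the blocks in $M$. At the coordinate $x$, the commutator $[t^{-1}h_\xi t,h'_M]$ acts as $\iota^{\xi(\phi_j(x))}$ on each block $j\in M$, and trivially elsewhere. Conjugate it by elements of $\Delta$ that shift the first $r$ blocks cyclically. For every $M$, $\xi$ and $k\in\Z/r$, this gives a word of bounded length that acts as $\iota^{\xi(\phi_{j+k}(x))}$ on the blocks $j\in M$, and trivially elsewhere.

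Let $W$ be the additive group of $r$-tuples $(\ell_1,\dots,\ell_r)$ of linear functionals on $\F_2^N$. It maps to $G^\Omega$ by acting as $\iota^{\ell_j(x)}$ on block $j$. The words just constructed are images of elements of $W$. Choosing $M,\xi,k$ uniformly and independently gives a measure $\nu$ on $W$. A non-trivial character of $W$ is given by a tuple $(x_1,\dots,x_r)$ with some $x_j\ne0$. We have $\xi(\phi_{j+k}(x_j))=1$ with probability at least $1/8$, and in that event the choice of $M$ makes the character a uniform sign. So (E4) applies with $\delta=1/16$, and every element of $W$ has $\E\lesssim\E(T)$.

Let $H\cong A_5$ act diagonally on the first $r$ blocks. The tuples $(\ell,\dots,\ell)$ give the elements $\iota^\ell$ of $H^\Omega$, and the diagonal of $H^\Omega$ lies in $\Delta$. Theorem \ref{thm_boolean}, transferred along the restriction map $H^{\F_2^N}\to H^\Omega$, gives $\E(H^\Omega)\lesssim\E(T)$. The involutions of $H$ move $4r\ge n/6$ points, so $H$ is $c$-large for an absolute $c$. By Lemma \ref{lem_transfer}, the groups $G^\Omega$ are good.
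\end{proof}

We can now prove Conjecture \ref{conj}. If $G^m$ is generated by $d$ elements, then its $m$ coordinates give distinct $d$-tuples in $G$, so $m\le|G|^d$. The conjecture therefore follows from the next statement.

\begin{theorem}\label{thm_powers}
For every simple group $G$ and every $m\ge1$, the group $G^m$ has a symmetric multiset $S$ with $|S|\lesssim1+\log m/\log|G|$ and $\gap(S)\gtrsim1$.
\end{theorem}

\begin{proof}
Since we may pass to quotients, it suffices to treat $G^\Omega$, where $\Omega=\F_2^N$ and $N=\max(1,\lceil\log_2m\rceil)$. Take $m_0$ from Theorem \ref{thm_seed} and put $a=\lfloor\log_2m_0\rfloor$. Then $a\ge2$ and $a\gtrsim\log|G|$, and $G^{\F_2^a}$ has a symmetric multiset $S_0$ with $|S_0|\lesssim1$ and $\gap(S_0)\gtrsim1$.

Take $D=\lceil5N/a\rceil$ maps $\phi_j$ satisfying the conclusion of Lemma \ref{lem_code}. Composition with $\phi_j$ is a homomorphism $G^{\F_2^a}\to G^\Omega$; call its image $K_j$. Let $S$ be the multiset union of the $D$ images of $S_0$. It has the required size, and $\Ex_j\E(K_j)\lesssim\E(S)$. Every $K_j$ contains the diagonal, so $\E(\Delta)\lesssim\E(S)$.

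Fix an involution $\iota$. For a functional $\xi$ on $\F_2^a$, the element $\iota^{\xi\circ\phi_j}$ lies in $K_j$. Hence $\Ex_{j,\xi}\,\E(\iota^{\xi\circ\phi_j})\lesssim\E(S)$. Every $x\ne0$ has $\xi(\phi_j(x))=1$ with probability at least $1/8$. By (E4) and (E2), $\E(\iota^\ell)\lesssim\E(S)$ for every linear functional $\ell$ on $\Omega$. Theorem \ref{thm_boolean} completes the proof.
\end{proof}

Combining Theorems \ref{thm_distinct} and \ref{thm_powers} gives the main result.

\begin{theorem}\label{thm_main}
There is an absolute constant $C$ with the following property. Let $d\ge1$ be an integer, and let $K$ be a finite direct product of quasisimple groups. Suppose that each simple group $G$ is the central quotient of at most $|G|^d$ factors, as is the case when $K$ is $d$-generated. Then $K$ has a symmetric generating multiset $S$ with $|S|\le Cd$ and $\gap(S)\ge1/C$.
\end{theorem}

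\begin{proof}
By Lemma \ref{lem_center} we may assume that $K=\prod_GG^{m_G}$, where the groups $G$ are simple and pairwise non-isomorphic. Apply Theorem \ref{thm_powers} to each $G^{m_G}$, and repeat the resulting multiset cyclically up to a common length $k\lesssim d$. We obtain elements $s_{G,1},\dots,s_{G,k}\in G^{m_G}$ with
$$\E(G^{m_G})\lesssim\frac1k\sum_{j=1}^k\E(s_{G,j}).$$

A simple group $G$ has at most $|G|^{1/2}$ conjugacy classes \cite{GR}, so some element $c_G$ has at least $|G|^{1/2}$ conjugates. Regard $c_G$ as an element of the diagonal subgroup $\Delta_G\le G^{m_G}$. Applying the theorem of Liebeck and Shalev in each coordinate gives
$$s_{G,j}=\prod_{b=1}^ru_{G,j,b}\,c_G\,u_{G,j,b}^{-1},\qquad u_{G,j,b}\in G^{m_G},$$
with $r$ absolute. Since $c_G$ is trivial outside $G^{m_G}$, this remains true in $K$ with $u_{j,b}=(u_{G,j,b})_G$ in place of $u_{G,j,b}$.

Let $S_*$ be the multiset that Theorem \ref{thm_distinct} provides for $\prod_G\Delta_G$. Let $S$ consist of $k$ copies of $S_*$ and all the elements $u_{j,b}^{\pm1}$. Then $|S|\lesssim d$, and $\E(c_G)\lesssim\E(S_*)\lesssim\E(S)$. For every $G$, (E1) now gives
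$$\E(G^{m_G})\lesssim\E(c_G)+\frac1k\sum_{j,b}\E(u_{j,b})\lesssim\E(S).$$
By (E3), $\gap(S)\gtrsim1$.
\end{proof}

\begin{remark}
By compactness, the profinite group $\prod_GG^{|G|^d}$, taken over all simple groups $G$, has a dense subgroup with at most $Cd$ generators whose translation action has spectral gap at least $1/C$.
\end{remark}

\subsection{Examples}

The first example shows that the bound on $|S|$ has the right order for every $G$ and every $d$.

\begin{example}\label{ex_size}
For a simple group $G$ and $m=|G|^d$, the least size of a symmetric multiset in $G^m$ with gap at least $1/C$ lies between $d$ and $Cd$.
\end{example}

\begin{proof}
The upper bound is Theorem \ref{thm_main}. A multiset with positive gap generates $G^m$, so $m\le|G|^{|S|}$.
\end{proof}

The second shows that the generators given by Theorem \ref{thm_simple} cannot be combined arbitrarily, even for two non-isomorphic factors.

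\begin{example}\label{ex_bad}
For $n\ge5$, the group $K=A_n\times A_{n+1}$ has a generating set $S$ of bounded size whose two projections have gap $\gtrsim1$, while $\gap(S)\le4/n$.
\end{example}

\begin{proof}
Take $S_0\subset A_n$ from Theorem \ref{thm_simple}, and let $\tau$ be the $3$-cycle $(n-1,n,n+1)$. Let $S$ consist of the pairs $(s,s)$, $s\in S_0$, and $(1,\tau^{\pm1})$. Since $A_{n+1}=A_n\cup A_n\tau A_n$, both projections have gap $\gtrsim1$ by (E1) and (E2). The factors are simple and non-isomorphic, so $S$ generates $K$.

Now let $K$ act on $\{1,\dots,n\}\times\{1,\dots,n+1\}$, and let $v$ be the indicator function of the pairs $(i,i)$. Each generator moves at most two of these pairs off the diagonal, so $\E(S)\le4$. On the other hand $\E(K)=2n^2/(n+1)\ge n$.
\end{proof}

\section{Open Questions}

\begin{itemize}
\item Can $S$ in Theorem \ref{thm_main} be taken to consist of only $d$ elements and their inverses, when $K$ is $d$-generated? The largest $d$-generated power of a simple group has just one such Cayley graph, and Lubotzky and Shomroni \cite{LuS} ask whether these graphs are expanders in bounded rank. Our proof adds generators at several points and does not decide this.

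\item The elements $a$ and $b$ in Theorem \ref{thm_rankone} are random, but the proof uses them only through \eqref{eq_small}. Is there an explicit choice, in particular for products of Suzuki groups?

\item The remark after Theorem \ref{thm_main} gives one finitely generated group that maps onto every simple group, with a spectral gap that is uniform over the products of these quotients. It gives no information about the other finite quotients. Can such a group be chosen to have property $(\tau)$ with respect to all of them? See \cite{EJK} for constructions of this kind.
\end{itemize}

\end{document}
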